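\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{MainCor}{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}

\newcommand{\CBbb}{\mathbb C}
\newcommand{\RBbb}{\mathbb R}
\newcommand{\ZBbb}{\mathbb Z}
\newcommand{\Oka}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\bn}{\rho^{k-1}_{r,d}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Brill-Noether Existence for Vector Bundles]
{On the Brill-Noether Existence Theorem \\ for Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On an arbitrary compact Riemann surface of genus $g\geq 3600$, semistable bundles of every rank, and of every slope between $5\sqrt g$ and $2g-2-5\sqrt g$, are shown to exist with at most one section fewer than the Brill-Noether number predicts. In lower genus the same holds away from slope $g-1$. The main construction restricts semihomogeneous bundles from an abelian surface.
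\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the higher rank analogue of the theorem of Kempf and Kleiman-Laksov, according to which special divisors exist on every compact Riemann surface whenever the Brill-Noether number is nonnegative (cf.\ \cite{ACGH}). For slopes between zero and one the existence problem was solved by Daskalopoulos and Wentworth \cite{DW} and by Brambila-Paz, Grzegorczyk and Newstead \cite{BGN}. We treat most of the remaining slopes, uniformly in the rank.

Let $\Sigma$ be any compact Riemann surface of genus $g$, and let $r$, $d$ be integers with
\begin{equation}
5\sqrt g\leq d/r\leq 2g-2-5\sqrt g\ ,\quad r\geq 2\ . \label{d-range}
\end{equation}
We write
$$
\chi=d-r(g-1)\ ,\qquad \bn=r^2(g-1)+1-k(k-\chi)\ .
$$

\begin{Main}
Suppose that \eqref{d-range} holds, together with at least one of the following: {\rm (a)} $|\chi|\geq 3r$; {\rm (b)} $g-1$ is a perfect square; {\rm (c)} $g\geq 3600$. If $k$ is a positive integer and
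\begin{equation}
\bn\geq|\chi|+2\ , \label{k-range}
\end{equation}
then $\Sigma$ carries a semistable bundle $E$ of rank $r$ and degree $d$ with $h^0(E)\geq k$.

In cases {\rm (a)} and {\rm (b)}, if $\Sigma$ is general and $k>\chi$, then $E$ may be taken to be stable, with $h^0(E)=k$ and with injective Petri map
$$
H^0(E)\otimes H^0(K\otimes E^\ast)\lra H^0(K\otimes\End E)\ .
$$
\end{Main}

The right hand side of \eqref{k-range} is smaller than the change in $\bn$ caused by giving up a single section. For fixed slope it is linear in $r$, whereas $\bn$ is quadratic. These observations, and a further argument for small slopes, lead to the following:

\begin{MainCor}
{\rm (i)} Let $g$, $r$, $d$ be as in the Main Theorem. If $\bn\geq 0$, then $\Sigma$ carries a semistable bundle of rank $r$ and degree $d$ with at least $k-1$ linearly independent sections.

{\rm (ii)} Let $g\geq 3600$, and let $\mu$ and $\lambda>0$ be rational numbers with
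$$
3\leq\mu\leq 2g-5\ ,\qquad \lambda(\lambda-\mu+g-1)<g-1\ .
$$
If $g-1$ is not a perfect square, assume that $\mu$ is at distance at least $7$ from $\sqrt g$ and from $2g-2-\sqrt g$. Then for every sufficiently large $r$ with $r\mu\in\ZBbb$, there is a semistable bundle on $\Sigma$ of rank $r$ and slope $\mu$ with at least $r\lambda$ linearly independent sections.
\end{MainCor}

The general existence theorem available until now is that of Teixidor i Bigas \cite{T} and Mercat \cite{Me2}. It requires
$\lceil k/r\rceil\,\lceil (k-\chi)/r\rceil\leq g-1$,
so that at a typical slope the number of sections lost is proportional to $r$. Further regions of the $(\mu,\lambda)$-plane were obtained by tensor products in \cite{BMNO,BN}; see \cite[\S 2]{BN} for a survey. These regions leave large areas below the hyperbola $\lambda(\lambda-\mu+g-1)=g-1$ uncovered, while part (ii) reaches the hyperbola itself. As an example, take $g=1001$, $r=1000$ and slope $400$. The Brill-Noether number predicts $1662$ sections, the theorem of Teixidor and Mercat provides $1000$, and the Main Theorem provides $1661$.

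Some restriction on the slope is unavoidable. For $0<d<2r$ one must have $r\leq d+(r-k)g$ by \cite{DW,BGN,Me1}, and so (ii) fails for $0<\mu<2$, $\mu\neq 1$. Note also that a stable bundle with $h^0=k$ and injective Petri map has $\bn\geq 0$. For such bundles the Main Theorem is therefore optimal to within one section. One would like to replace \eqref{k-range} by $\bn\geq 1$, and we have not been able to do so. Proposition \ref{P:construction} does give existence for $\bn\geq 2$, but subject to a finite arithmetic test.

Our method is to choose a surface to suit the numbers $r$, $d$, $k$. We take an abelian surface whose N\'eron-Severi group is generated by a curve $C$ of genus $g$ and by the first Chern class of a semihomogeneous bundle $W$ of rank $r$ with $k$ sections. The restriction of $W$ to $C$ is stable. If its Petri map is injective, it deforms to the general curve together with its sections. We show that a kernel would force a class of a special kind into the N\'eron-Severi group, and that under \eqref{k-range} the group is too sparse to contain one. The only exception comes from Pell's equation and occurs near slope $g-1$, where in large genus we use bundles of rank two instead.

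The study of multiplication maps by means of Pontryagin products and the ideal sheaf of a point is due to Pareschi \cite{P}; see also \cite{JP,AP}. The use of wall crossing for the latter sheaf follows Lahoz and Rojas \cite{LR,R}, and Pell's equation appears in \cite{R} for Picard number one. The walls in question were described by Yanagida and Yoshioka \cite{YY}. For line bundles on curves in abelian surfaces, see \cite{BL}.

\section{Semihomogeneous Bundles} \label{S:semihom}

Let $A$ be an abelian surface, and let $\I$ be the ideal sheaf of the origin. The Mukai vector of an object $F$ of the derived category is $v(F)=(\rk F,c_1(F),\chi(F))$, and the Mukai pairing is
$$
\langle(a,\xi,b),(a',\xi',b')\rangle=\xi\cdot\xi'-ab'-a'b\ .
$$
If $\rk F>0$ we put $\delta(F)=c_1(F)/\rk F$. A bundle $W$ is semihomogeneous if each of its translates has the form $W\otimes P$ with $P\in\Pic^0(A)$. This property is preserved by duals and tensor products. We need the following results of Mukai \cite{Mu} (see also \cite[\S 2]{CNY}).
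\begin{itemize}
\item[(S1)] Every primitive isotropic vector of positive rank is the Mukai vector of a simple semihomogeneous bundle. Conversely, a simple torsion free sheaf with isotropic Mukai vector is a semihomogeneous bundle.
\item[(S2)] A simple semihomogeneous bundle is slope stable for every polarization, and its pullback by a suitable isogeny is a direct sum of copies of one line bundle. Every semihomogeneous bundle is an iterated extension of simple ones with the same $\delta$.
\item[(S3)] If $W$ is simple and semihomogeneous, then $W\otimes W^\ast$ is the direct sum of those $\eta\in\Pic^0(A)$ for which $W\otimes\eta\simeq W$.
\end{itemize}
By (S2), if $W$ is semihomogeneous and $H^0(W)\neq 0$, then $\delta(W)$ is nef. If $\delta(W)$ is ample, then $W$ has cohomology only in degree $0$, and $W^\ast$ only in degree $2$.

Next, we recall the stability conditions of \cite[\S\S 6, 14, 15]{Br}. Let $w=B+i\omega$, where $B,\omega\in\NS(A)_\RBbb$ and $\omega$ is ample. The stability condition $\sigma_w$ has central charge $Z_w(F)=-\int e^{-w}\ch F$. Its heart consists of the complexes $F$ in degrees $-1,0$ such that $\mathcal H^{-1}(F)$ is torsion free with Harder-Narasimhan $\omega$-slopes $\leq B\cdot\omega$, while those of $\mathcal H^0(F)$ modulo torsion are $>B\cdot\omega$. Stability is open in $w$, and semistability is closed. Stable objects are simple and satisfy $v^2\geq 0$. Finally, if $B$, $\omega$ are rational and $F$ is a slope stable torsion free sheaf with $(\delta(F)-B)\cdot\omega>0$, then $F$ is $\sigma_{B+it\omega}$-stable for $t\gg0$.

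The vectors whose central charge lies on a given real line form a space on which the pairing has exactly one positive direction, and $\ker Z_w$ is negative definite. Hence the vectors $v$, $v'$ of two stable objects of equal phase lie in the same closed positive cone, and so
\begin{equation}
\langle v,v'\rangle>0\ ,\ \text{unless $v$, $v'$ are isotropic and proportional.} \label{E:cone}
\end{equation}
In particular, the stable factors of a semistable object with $v^2=0$ have vectors proportional to $v$, and such an object remains semistable as $t$ varies. This applies to semihomogeneous bundles.

\begin{Lem}[{cf.\ \cite{YY,R}}] \label{L:wall}
Let $B$, $\omega$ be rational with $B\cdot\omega<0$, and write $\sigma_t=\sigma_{B+it\omega}$. Suppose that $\I$ is not $\sigma_{t_0}$-semistable. Then there is an exact sequence $0\to G\to\I\to Q\to 0$ in the heart with the following properties:
\begin{itemize}
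\item[(i)] $G$ is a semihomogeneous bundle with $v(G)=(a,-\ell,a-1)$, where $a\geq1$, the class $\ell$ is nef and nonzero, and $\ell^2=2a(a-1)$;
\item[(ii)] $G$ and $\I$ have the same phase at some $t_1>t_0$;
\item[(iii)] at $t_0$, the object $Q$ is semistable and has smaller phase than $\I$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $t_1$ be the largest value of $t$ at which $\I$ is not stable. Then $\I$ is strictly semistable at $t_1$, and $t_1>t_0$. The vectors $v_j$ of its stable factors satisfy
$$
2=v(\I)^2=\sum_j v_j^2+2\sum_{j<j'}\langle v_j,v_{j'}\rangle\ .
$$
By \eqref{E:cone}, all $v_j$ are isotropic, one pair has product $1$, and all other products vanish. A third vector would be proportional to both members of that pair, which is impossible. So there are exactly two factors $G$ and $Q$, and they are semistable for all $t$. The order of the phases of $Q$ and $\I$ is given by the sign of an affine function of $t^2$. This function vanishes at $t_1$, and $Q$ has the larger phase for $t>t_1$. This proves (ii) and (iii).

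As a subobject of a sheaf, $G$ is a sheaf, and it has positive rank because it maps nontrivially to $\I$. Its phase tends to $0$ as $t\to\infty$, and that of a torsion sheaf does not. Thus $G$ is torsion free, and by (S1) it is a semihomogeneous bundle. The equations $\langle v(\I),v(G)\rangle=1$ and $v(G)^2=0$ give the stated form of $v(G)$. Since $H^0(G^\ast)\neq0$, the class $\ell$ is nef. If $\ell=0$, then $G\in\Pic^0(A)$, which contradicts $\Hom(G,\I)\neq0$.
\end{proof}

\begin{Prop} \label{P:point}
Let $U$ be a semihomogeneous bundle such that $\xi=\delta(U)$ is ample and $\xi^2<2$. If a nonzero section of $U$ vanishes at the origin, then there are an integer $a\geq1$ and a nonzero class $\ell\in\NS(A)$ such that $\ell^2=2a(a-1)$ and both $\ell$ and $a\xi-\ell$ are nef.
\end{Prop}

\begin{proof}
Take $\omega=\xi$ and $B=-(1+t_0)\xi$, with $t_0>0$ small and rational. Both $U^\ast$ and $\I$ lie in the heart. At $t_0$ the bundle $U^\ast$ is semistable of phase $1/2$. The central charge of $\I$ has real part $1-(1+2t_0)\xi^2/2>0$, so $\I$ has phase less than $1/2$. Since $\Hom(U^\ast,\I)\neq0$, the sheaf $\I$ is not semistable, and Lemma \ref{L:wall} applies. By (iii) we have $\Hom(U^\ast,Q)=0$. Hence $H^0(U\otimes G)\neq0$, and $\xi-\ell/a$ is nef.
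\end{proof}

\section{Technical Lemmas} \label{S:technical}

From now on $g\geq3$, and we abbreviate $h=g-1$, $q=\sqrt h$. The first lemma is standard. It reduces the problem to a single curve.

\begin{Lem} \label{L:deform}
{\rm (i)} If the general curve of genus $g$ carries a semistable bundle of rank $r$ and degree $d$ with $h^0\geq k$, then every smooth curve of genus $g$ does.

{\rm (ii)} This is the case if some smooth curve $C$ of genus $g$ carries such a bundle $E$, with a $k$-dimensional subspace $V\subset H^0(E)$ for which the Petri map
$V\otimes H^0(K\otimes E^\ast)\to H^0(K\otimes\End E)$
is injective. If moreover $E$ is stable and $V=H^0(E)$, then the general curve carries a stable bundle with $h^0=k$ and injective Petri map.
\end{Lem}

\begin{proof}
Part (i) follows from semicontinuity and the properness of the relative moduli space of semistable bundles \cite{Si}.

For (ii), let $T$ be the base of a versal deformation of $C$, and $S$ that of the pair $(C,E)$. The map $S\to T$ is smooth, with relative tangent space $H^1(\End E)$. Near $(C,E)$, cohomology is computed by a map of vector bundles $F^0\to F^1$ on $S$. The $k$-dimensional spaces of sections form the zero scheme $Y$ of a section of $\mathcal V^\ast\otimes F^1$ on the Grassmann bundle ${\rm Gr}(k,F^0)$, where $\mathcal V$ is the tautological subbundle. At $(C,E,V)$, the derivative of this section along the fiber over $T$ has the same cokernel as the cup product map
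$H^1(\End E)\to\Hom(V,H^1(E))$.
This map is dual to the Petri map, so it is onto. Thus $Y\to T$ is smooth at $(C,E,V)$, and its image contains an open set. All the properties in the statement are open on $Y$.
\end{proof}

Now let $r$, $d$, $k$ be positive integers. Put $k'=k-\chi$ and $s=r^2h-kk'=\bn-1$, and assume
\begin{equation}
k'\geq1\ ,\quad s\geq1\ ,\quad d<2rh\ ,\quad d^2-4rkh>1\ . \label{E:standing}
\end{equation}
There are then real numbers $0<z_2<z_1<1$ with
\begin{equation}
z_1+z_2=\frac d{rh}\ ,\quad z_1z_2=\frac k{rh}\ ,\quad (1-z_1)(1-z_2)=\frac{k'}{rh}\ . \label{E:roots}
\end{equation}
Give $\RBbb^2$ the product $x\cdot y=x_1y_2+x_2y_1$, and set
$$
H=(q,q)\ ,\quad c=rq\,(z_1,z_2)\ ,\quad \xi=q\,\bigl(z_1(1-z_1),\,z_2(1-z_2)\bigr)\ .
$$
Then $\Lambda=\ZBbb c\oplus\ZBbb H$ is an even lattice of signature $(1,1)$, with
$$
c^2=2rk\ ,\quad c\cdot H=d\ ,\quad H^2=2h\ .
$$
By an \emph{obstruction} we mean a pair $(a,\ell)$, where $a\geq1$ is an integer and $0\neq\ell\in\Lambda$, such that
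$$
\ell_1\ell_2=a(a-1)\ ,\qquad 0\leq\ell_j\leq a\xi_j\quad(j=1,2)\ .
$$
Since $\xi_1\xi_2=1-s/(r^2h)$, an obstruction has $a\leq r^2h/s$. Its existence can therefore be decided by a finite computation.

\begin{Prop} \label{P:construction}
Assume \eqref{E:standing}, and suppose that there is no obstruction. Then there exist an abelian surface $A$ with $\NS(A)=\Lambda$, a simple semihomogeneous bundle $W$ with $v(W)=(r,c,k)$, and a smooth curve $C\subset A$ of class $H$ and genus $g$, with the following properties: $E=W|_C$ is stable, $H^0(C,E)=H^0(A,W)$ has dimension $k$, and the Petri map of $E$ is injective.
\end{Prop}

\begin{proof}
Every even lattice of signature $(1,1)$ is the N\'eron-Severi lattice of an abelian surface \cite[\S\S1--2]{Mo}. Choose $A$ with $\NS(A)=\Lambda$ and $H$ ample. The nef cone is then the closed positive quadrant. Let $W$ be given by (S1), let $L$ be a line bundle of class $H$, and put $W'=W^\ast\otimes L$. Then $v(W')=(r,c',k')$, where $c'=rq(1-z_1,1-z_2)$. Both $c$ and $c'$ are ample, so $h^0(W)=k$ and $h^0(W')=k'$.

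We first show that the multiplication map
$$
m_L:H^0(W)\otimes H^0(W')\lra H^0(W\otimes W')
$$
is injective. Define $p:A\times A\to A$ by $p(x,y)=y-x$, and let $U=p_\ast(W\boxtimes W')$. On each fiber of $p$ the bundle $W\boxtimes W'$ is semihomogeneous with $\delta=H$. Hence there are no higher direct images, and $U$ is a vector bundle of rank $r^2h$. The map $m_L$ is the evaluation of sections of $U$ at the origin.

Let $P\in\Pic^0(A)$. Because $c$ and $c'$ are ample, $W\otimes P^{-1}$ and $W'\otimes P$ are translates of $W$ and $W'$. By the projection formula, $U\otimes P$ is a translate of $U$. The group of pairs $(x,P)$ with $t_x^\ast U\simeq U\otimes P$ thus has dimension at least two. Its projection to $A$ has finite kernel, as one sees by taking determinants, and so is onto. In other words, $U$ is semihomogeneous. Grothendieck-Riemann-Roch and \eqref{E:roots} give
$$
\delta(U)=\frac{k'c+kc'}{r^2h}=\xi\ ,
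$$
and $\xi^2<2$ because $s\geq1$. As there is no obstruction, Proposition \ref{P:point} shows that $m_L$ is injective.

By (S3) the target of $m_L$ is $\bigoplus_\eta H^0(L\otimes\eta)$. Since $kk'<r^2h$, some summand $H^0(L\otimes\eta)$ is not contained in the image. An isomorphism $W^\ast\otimes\eta\simeq W^\ast$ identifies $m_{L\otimes\eta}$ with $m_L$, and it carries $H^0(L\otimes\eta)\cdot{\rm id}_W$ onto this summand. After replacing $L$ by $L\otimes\eta$, we may therefore assume that $f\cdot{\rm id}_W$ lies outside the image of $m_L$ for general $f\in H^0(L)$.

Let $C$ be the zero divisor of such an $f$. The general member of a polarization of type $(1,h)$, $h\geq2$, is smooth unless $A$ contains an elliptic curve of degree one \cite[\S10.1]{BiL}. Such a curve would span a unimodular lattice with $H$, which is excluded by $d^2-4rkh>1$. So $C$ is smooth of genus $g$, and $K_C=L|_C$. The bundles $W(-C)=W'^\ast$ and $W'(-C)=W^\ast$ have cohomology only in degree $2$. Hence
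$$
H^0(C,E)=H^0(W)\ ,\qquad H^0(C,K_C\otimes E^\ast)=H^0(W')\ .
$$
The Petri map is $m_L$ followed by restriction to $C$. Since $W$ is simple, the kernel of the restriction is spanned by $f\cdot{\rm id}_W$. The Petri map is therefore injective.

It remains to prove stability. The bundle $E$ is simple, because $H^1(W\otimes W^\ast(-C))=0$. By (S2), its pullback to a connected \'etale Galois cover of $C$ is a sum of copies of one line bundle. Thus $E$ is semistable, and a subbundle of the same slope pulls back to a direct summand. Averaging the projection over the Galois group shows that it is a direct summand of $E$. Hence $E$ is stable.
\end{proof}

\begin{Lem} \label{L:arith}
Assume \eqref{E:standing} and the following:
\begin{itemize}
\item[(i)] $s>|\chi|$;
\item[(ii)] $z_j(1-z_j)<r(z_1-z_2)$ for $j=1,2$;
\item[(iii)] either $h$ is a perfect square, or $|\chi|(z_1-z_2)\geq r$.
\end{itemize}
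Then there is no obstruction.
\end{Lem}

\begin{proof}
Put $\varepsilon=s/(r^2h)$, and let $\xi_+\geq\xi_-$ be the two coordinates of $\xi$. By \eqref{E:roots},
\begin{equation}
\xi_+\xi_-=1-\varepsilon\ ,\qquad \xi_+-\xi_-=\frac{|\chi|(z_1-z_2)}{rq}\ . \label{E:xi}
\end{equation}
Suppose that $(a,\ell)$ is an obstruction, with $\ell=xc+yH$. Then $1\leq a\leq1/\varepsilon$. The two numbers $\ell_j/(a\xi_j)$ lie in $[0,1]$, so each is at least as large as their product $(a-1)/(a(1-\varepsilon))$. It follows that
$$
|x|\,rq(z_1-z_2)=|\ell_1-\ell_2|\leq a\xi_+-\frac{a-1}{1-\varepsilon}\,\xi_-\ .
$$
The right hand side is an affine function of $a$. Its values at $a=1$ and $a=1/\varepsilon$ are
$$
\xi_+\qquad\text{and}\qquad\frac{\xi_+-\xi_-}{\varepsilon}=\frac{|\chi|}{s}\,rq(z_1-z_2)\ .
$$
By (ii) and (i), both are less than $rq(z_1-z_2)$. Hence $x=0$.

Thus $\ell=yH$, with $y\geq1$ and $hy^2=a(a-1)$. A positive number $a(a-1)$ is not a square, so $h$ is not a square either. Moreover $\xi_-\geq yq/a$, and therefore $\xi_+<a/(yq)=yq/(a-1)$. We obtain
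$$
\xi_+-\xi_-<\frac{yq}{a(a-1)}=\frac1{yq}\leq\frac1q\ .
$$
In view of \eqref{E:xi}, this contradicts (iii).
\end{proof}

The last two lemmas will be used when (iii) fails. The extensions appearing in the first are familiar from \cite{V,BF}. As in \cite{DW}, instability is reduced by passing to a nonsplit extension in which all sections lift.

\begin{Lem} \label{L:ranktwo}
A general curve of genus $g\geq3600$ carries a stable bundle $F$ of rank two and determinant $K$ with $h^0(F)>2\sqrt g+4.9$.
\end{Lem}

\begin{proof}
Let $n$ be the largest integer with $n(n+1)\leq2g$, and let $b=\lfloor g/n\rfloor$. Then $n>\sqrt{2g}-3/2$ and $n/2\leq b<n$. Since $\sqrt g\geq60$,
$$
n+b>2.12\sqrt g-2.25>2\sqrt g+4.9\ .
$$
Consider the bundles $F$ of rank two with determinant $K$ and $h^0(F)\geq n+b$, and denote by $h+e(F)$ the maximal degree of a line subbundle. Since $nb\leq g$, there is a line bundle $N_0$ of degree $h+n-b$ with $h^0(N_0)\geq n$. Then $N_0\oplus KN_0^{-1}$ is such a bundle, with $e=n-b$.

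Suppose that none of these bundles is stable, and choose one with $e=e(F)$ minimal, so that $0\leq e\leq n-b$. Let $N\subset F$ have degree $h+e$, and put $n'=h^0(N)$ and $b'=h^0(KN^{-1})=n'-e$. Then $n'+b'\geq n+b>2\sqrt g$, while $n'b'\leq g$ by the Brill-Noether theorem. Hence $e>0$. Also $n'\leq n$, for otherwise $b'\geq b+1$ and $n'b'>g$. Thus
$$
\dim{\rm Sym}^2H^0(N)\leq g<h+2e\leq h^0(N^2)\ ,
$$
and some nonzero element of $H^0(N^2)^\ast={\rm Ext}^1(N,KN^{-1})$ annihilates all products of sections of $N$. In the corresponding extension $0\to KN^{-1}\to F'\to N\to0$ every section of $N$ lifts, so $h^0(F')=n'+b'$. As the extension does not split, $e(F')<e$. This is a contradiction.
\end{proof}

For sums of line bundles the next statement is due to Mercat \cite{Me2}.

\begin{Lem} \label{L:modify}
Let $E_0=\bigoplus F_i$, where the $F_i$ are pairwise nonisomorphic stable bundles of rank at most two, all of the same integral slope. For every $t\geq0$ there is a semistable bundle containing $E_0$ as a subsheaf of colength $t$.
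\end{Lem}

\begin{proof}
We may assume that the slope is zero. Let $r=\rk E_0$. We claim that the Quot scheme of subsheaves of $E_0$ of rank $r'$ and degree $-e$ has dimension at most $re$.

Each of its components contains a point fixed by the torus which rescales the summands. Such a point has the form $\bigoplus F_i'$ with $F_i'\subset F_i$, and the tangent space there is $\bigoplus_{i,j}\Hom(F_i',F_j/F_j')$. The claim follows by summation once we know that
$$
\dim\Hom(F',Q)\leq\rk F'\deg Q-\rk Q\deg F'
$$
for $F'=F_i'$ and $Q=F_j/F_j'$. The torsion of $Q$ contributes equally to both sides, so we may discard it. Replacing $F'$ by its saturation then lowers the left side by no more than the right. We may thus assume that $F'$ is a nonzero subbundle and $Q$ a nonzero quotient bundle. If $F'=F_i$ and $Q=F_j$, then $i\neq j$ and both sides vanish. Otherwise one of them is a line bundle, and $G=F'^\ast\otimes Q$ is stable with slope a positive integer $n$. For a general effective divisor $D$ of degree $n$, the bundle $G(-D)$ is stable of degree zero and nontrivial, so it has no sections. Hence $h^0(G)\leq\deg G$, which proves the claim.

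Now choose $t$ general lines in fibers of $E_0$, and let $E\supset E_0$ be the sheaf of sections with at most simple poles in these directions. Suppose that a subbundle $E'\subset E$ of rank $r'$ has slope greater than $t/r$. Let $E'\cap E_0$ have degree $-e\leq0$ and contain $t'$ of the lines. Then $t'-e=\deg E'>t'r'/r$, that is,
$$
re+t'r'<t'r\ .
$$
By the claim, the left side bounds the dimension of the set of $t'$-tuples of lines lying in a subbundle of $E_0$ of rank $r'$ and degree $-e$. The right side is the dimension of the set of all $t'$-tuples. Only finitely many triples $(r',e,t')$ can occur, so this contradicts the generality of the lines.
\end{proof}

\section{Proof of the Main Theorem} \label{S:proof}

If $k\leq\chi$, any semistable bundle will do, by Riemann-Roch. So let $k'=k-\chi\geq1$. Serre duality interchanges $k$ and $k'$ and preserves the hypotheses, (semi)stability, and the Petri map. We may therefore assume that $\chi\leq0$. Put $\mu=d/r$ and $\lambda=k/r$. Then $5q<\mu\leq h$, so that $h>25$, and \eqref{k-range} says that $s>|\chi|$.

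The function $\mu\mapsto(\mu/q)(\mu/q+h-\mu)-h$ is concave. It equals $(q-2)^2$ at $\mu=2q$ and vanishes at $\mu=h$, so it is nonnegative in between. Since $\lambda(\lambda+h-\mu)<h$, we conclude that $\lambda<\mu/q$. Consequently
\begin{equation}
\frac{4rkh}{d^2}=\frac{4\lambda h}{\mu^2}<\frac45\ . \label{E:ratio}
\end{equation}
This gives \eqref{E:standing}, and also
\begin{equation}
z_1-z_2>\frac{z_1+z_2}{\sqrt5}=\frac{\mu}{\sqrt5\,h}\ . \label{E:gap}
\end{equation}
In particular $z_1<2(z_1-z_2)$. As $r\geq2$, conditions (i) and (ii) of Lemma \ref{L:arith} hold. We distinguish two cases, according to whether (iii) does.

\medskip
\noindent\emph{Case I}\@. Suppose that (iii) holds. Then there is no obstruction, and Proposition \ref{P:construction} and Lemma \ref{L:deform} give all the assertions of the theorem. This case includes hypothesis (b). It also includes (a), for then $3\leq\mu\leq h-3$, and by \eqref{E:gap}
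$$
\frac{|\chi|(z_1-z_2)}r>\frac{\mu(h-\mu)}{\sqrt5\,h}\geq\frac{3(h-3)}{\sqrt5\,h}>1\ .
$$

\medskip
\noindent\emph{Case II}\@. Suppose that (iii) fails. Then $h-\mu<3$ and $g\geq3600$. Since $\lambda<q$,
$$
(z_1-z_2)^2=\frac{\mu^2}{h^2}-\frac{4\lambda}h>1-\frac6h-\frac4q>0.93\ ,
$$
and the failure of (iii) gives $|\chi|<1.05\,r$. From $k'(k'-|\chi|)<r^2h$ we now obtain
$$
k'<r(\sqrt g+0.53)\ .
$$

By Lemma \ref{L:deform} (i) we may take $\Sigma$ to be general. Let $F$ be as in Lemma \ref{L:ranktwo}. The bundles $F(x-y)$, $x,y\in\Sigma$, are stable of slope $h$ and have more than $2\sqrt g+2.9$ sections. Their determinants show that they fall into infinitely many isomorphism classes. Let $E_0$ be the direct sum of $\lfloor r/2\rfloor$ nonisomorphic ones and, if $r$ is odd, of a line bundle of degree $h$ with at least $\lfloor\sqrt g\rfloor$ sections. Then $h^0(E_0)-r\sqrt g$ exceeds $1.45\,r$ if $r$ is even, and $1.45(r-1)-1$ if $r$ is odd. In both cases this is more than $0.53\,r$, and so $h^0(E_0)>k'$.

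By Lemma \ref{L:modify}, $E_0$ is contained in a semistable bundle $E_1$ of rank $r$ and degree $rh+|\chi|$. The bundle $E=K\otimes E_1^\ast$ is semistable of degree $d$, and
$$
h^0(E)=h^0(E_1)-|\chi|\geq k'-|\chi|=k\ .
$$
The Main Theorem is proved. \qed

\section{Bundles of Small Slope}

It remains to prove the Corollary. In part (i), if $k\leq1$ or $k'\leq1$, the assertion follows from Riemann-Roch. Otherwise
$$
\rho^{k-2}_{r,d}=\bn+k+k'-1\geq|\chi|+3\ ,
$$
and the Main Theorem applies with $k-1$ in place of $k$.

In part (ii), Serre duality and Riemann-Roch allow us to assume $\mu\leq h$. Let $d=r\mu$, and let $k$ be the largest integer for which $s>|\chi|$. As $r\to\infty$, the ratio $k/r$ tends to the positive root $\lambda_0$ of $\lambda_0(\lambda_0+h-\mu)=h$, and $\lambda_0>\lambda$. It therefore suffices to find, for large $r$, a semistable bundle with $k$ sections. For $\mu\geq5\sqrt g$ this is the Main Theorem. For $3\sqrt g\leq\mu\leq5\sqrt g$ we have $k/r<h/(h-\mu)<1.1$, so \eqref{E:ratio} still holds and Case I above applies.

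Assume then that $3\leq\mu<3\sqrt g$, and that $r$ is large. We shall apply Proposition \ref{P:construction} in rank $m=k-r$ and pass to the dual of the kernel of the evaluation map.

\medskip
\noindent\emph{Step 1}\@. We have $1<\lambda_0<1.06$, and $m\to\infty$ with $r$. For the triple $(m,d,k)$ put $\chi^\ast=d-mh$ and $k^\ast=k-\chi^\ast$. This triple has the same value of $s$ as $(r,d,k)$, namely $kd-k^2-rmh$. The identity $h(\lambda_0-1)=\lambda_0(\mu-\lambda_0)$ gives
$$
\frac k{mh}\lra\frac1{\mu-\lambda_0}<0.52\ ,\qquad
\frac{k^\ast}{mh}\lra\frac{\mu-\lambda_0}h<0.051\ .
$$
From now on $z_1$, $z_2$, $c$ and $\Lambda$ refer to $(m,d,k)$. Thus the $z_j$ are the roots of
$$
\frac k{mh}(1-z)+\frac{k^\ast}{mh}\,z-z(1-z)\ .
$$
This polynomial is positive at $0$ and $1$, and negative at $0.6$ and $0.8$. Using also $z_2>z_1z_2=k/(mh)$, we find
\begin{equation}
\frac1{3\sqrt g}<z_2<0.6\ ,\qquad 0.8<z_1<1\ . \label{E:small}
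\end{equation}
Hence \eqref{E:standing} and condition (ii) of Lemma \ref{L:arith} hold for $(m,d,k)$. So does (i), because $|\chi^\ast|\leq\max(d,mh)<0.06\,rh<|\chi|<s$. If $h$ is not a square, then
$$
\frac{|\chi^\ast|}m\lra\left|\frac h{\mu-\lambda_0}-(\mu-\lambda_0)\right|\geq|q-\mu+\lambda_0|>5\ ,
$$
since $|\mu-\sqrt g|\geq7$. As $z_1-z_2>0.2$, condition (iii) holds as well.

Let $A$, $W$, $C$ be given by Proposition \ref{P:construction}, and let $V=H^0(W)$. Denote by $N$ the complex $[W^\ast\to V^\ast\otimes\Oka_A]$, in degrees $-1$ and $0$. Its Mukai vector is $(r,c,-k)$. Put
$$
\nu=\frac cr\ ,\qquad R=\frac h4-\frac{k^2}{r^2}\ ,\qquad w^\pm=\nu\pm\frac H2+i\,(T,R/T)\ .
$$

\medskip
\noindent\emph{Step 2}\@. We show that for large $T$ the complex $N$ is semistable for both $\sigma_{w^+}$ and $\sigma_{w^-}$.

The Fourier-Mukai transform $\Phi$ to the dual surface $\widehat A$ acts on Mukai vectors by $(a,x,b)\mapsto(b,-\hat x,a)$, where $x\mapsto\hat x$ is an isometry $\NS(A)\to\NS(\widehat A)$ preserving ample classes. Choose coordinates on $\NS(\widehat A)_\RBbb$ so that $\hat x=(x_2,x_1)$. An object is then $\sigma_w$-semistable if and only if its transform is $\sigma_{w'}$-semistable, where $w'=(-1/w_1,-1/w_2)$; see \cite[\S15]{Br} and \cite{YY}.

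We have $\Phi(\Oka_A)=\Oka_0[-2]$ and $\Phi(W^\ast)=F[-2]$, where $F$ is a simple semihomogeneous bundle with $\delta(F)=(1/(qz_1),1/(qz_2))$. The universal map $W^\ast\to V^\ast\otimes\Oka_A$ becomes the restriction of $F$ to its fiber at the origin. Thus $\Phi(N)=F\otimes\I[-1]$, where $\I$ now denotes the ideal of the origin in $\widehat A$. An object is semistable if and only if its pullback by an isogeny is semistable for the pulled back parameter, since the Harder-Narasimhan filtration descends (cf.\ \cite[\S6]{BMS}). By (S2), it is therefore enough to show that $\I$ is $\sigma_\zeta$-semistable, where
$$
\zeta_j=-\frac1{w_j^\pm}-\frac1{qz_j}\ .
$$

As $T\to\infty$,
$$
-{\rm Re}\,\zeta\lra\left(\frac1{qz_1}\ ,\ \frac1{qz_2}+\frac1{\nu_2\pm q/2}\right),\qquad
\frac{{\rm Im}\,\zeta_1}{{\rm Im}\,\zeta_2}\lra\frac{(\nu_2\pm q/2)^2}R\ .
$$
Here $q>59$ and $0<\nu_2=k/(rqz_1)<0.03$, so the last limit lies between $0.99$ and $1.01$. Fix a large $T$. After a change of coordinates $(x_1,x_2)\mapsto(x_1/\theta,\theta x_2)$ with $0.99<\theta<1.01$, we have $\zeta=-\beta+it_0(1,1)$ with $t_0>0$, and \eqref{E:small} gives
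\begin{equation}
0.9/q<\beta_1<0.03\ ,\qquad -0.4/q<\beta_2<3.2\ . \label{E:beta}
\end{equation}
These inequalities are open and semistability is closed. We may thus assume that the real and imaginary parts of $\zeta$ are rational classes.

Suppose that $\I$ is not semistable. As $\beta_1+\beta_2>0$, Lemma \ref{L:wall} provides $a$, $\ell$ and $t_1$. At $t_1$, the central charges of $v(\I)=(1,0,-1)$ and of $v(G)-a\,v(\I)=(0,-\ell,2a-1)$ are proportional over $\RBbb$. Written out, this says that
$$
(2a-1)(\beta_1+\beta_2)=\ell_1(1+t_1^2+\beta_2^2)+\ell_2(1+t_1^2+\beta_1^2)\ .
$$
Since $2a-1\leq2\sqrt{\ell_1\ell_2}+1$, we obtain
$$
\beta_1+\beta_2\geq(1+\beta_2^2)\,\ell_1-2(\beta_1+\beta_2)\sqrt{\ell_1\ell_2}+(1+\beta_1^2)\,\ell_2\ .
$$
The right side is a positive definite quadratic form in $\sqrt{\ell_1}$, $\sqrt{\ell_2}$. Its smaller eigenvalue is at least the determinant $(1-\beta_1\beta_2)^2$ divided by the trace $2+\beta_1^2+\beta_2^2$. By \eqref{E:beta} this yields $\ell_1+\ell_2<49$, and so $\ell_1+\ell_2<50$ in the original coordinates. On the other hand, write $\ell=x\hat c+y\widehat H$. If $x\neq0$, then $\ell_1+\ell_2\geq|\ell_1-\ell_2|>0.2\,mq$. If $x=0$, then $\ell_1+\ell_2\geq2q$. For $m\geq10$ both numbers exceed $100$, a contradiction.

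\medskip
\noindent\emph{Step 3}\@. The central charge of $N$ is
$$
Z_w(N)=-r\left((w_1-\nu_1)(w_2-\nu_2)-k^2/r^2\right)\ .
$$
It is a positive multiple of $i$ at $w^-$ and a negative multiple at $w^+$. Since $\mathcal H^0(N)\neq0$, only $N$ or $N[1]$ can lie in the heart. As $w^+=w^-+H$, Step 2 shows that $N$ and $N(-C)[1]$ are both $\sigma_{w^-}$-semistable of phase $1/2$. The same then holds for the cone of $N(-C)\to N$, which is the complex $[W^\ast|_C\to V^\ast\otimes\Oka_C]$.

This complex lies in the heart, so its cohomology in degree $-1$ is torsion free on $A$, and hence zero. We obtain an exact sequence
$$
0\lra W^\ast|_C\lra V^\ast\otimes\Oka_C\lra E\lra0\ ,
$$
in which $E$ is a $\sigma_{w^-}$-semistable sheaf of rank $r$ and degree $d$ on $C$. Subsheaves of $E$ are subobjects in the heart, and the phase of a sheaf on $C$ increases with its slope. Thus $E$ is a semistable vector bundle.

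Since $H^0(W^\ast|_C)=0$, the space $V^\ast$ is a $k$-dimensional subspace of $H^0(E)$. The sequence above and its dual show that the Petri maps of $(E,V^\ast)$ and of $(W|_C,V)$ have the same kernel, namely $H^0(C,K_C\otimes E^\ast\otimes W^\ast)$. This kernel is zero by Proposition \ref{P:construction}, and Lemma \ref{L:deform} finishes the proof of the Corollary. \qed

\begin{thebibliography}{BMNO}

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, and J. Harris, \emph{Geometry of Algebraic Curves, Vol. I}, Springer, 1985.

\bibitem[AP]{AP} N. Alvarado and G. Pareschi, \emph{Semihomogenous vector bundles, $\mathbb Q$-twisted sheaves, duality, and linear systems on abelian varieties}, arXiv:2407.20646.

\bibitem[BF]{BF} A. Bertram and B. Feinberg, \emph{On stable rank two bundles with canonical determinant and many sections}, in Algebraic Geometry, Lecture Notes in Pure and Appl. Math. 200, Dekker, 1998.

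\bibitem[BGN]{BGN} L. Brambila-Paz, I. Grzegorczyk, and P. E. Newstead, \emph{Geography of Brill-Noether loci for small slopes}, J. Algebraic Geom. 6 (1997).

\bibitem[BiL]{BiL} C. Birkenhake and H. Lange, \emph{Complex Abelian Varieties}, 2nd ed., Springer, 2004.

\bibitem[BL]{BL} A. Bayer and C. Li, \emph{Brill-Noether theory for curves on generic abelian surfaces}, Pure Appl. Math. Q. 13 (2017).

\bibitem[BMNO]{BMNO} L. Brambila-Paz, V. Mercat, P. E. Newstead, and F. Ongay, \emph{Nonemptiness of Brill-Noether loci}, Internat. J. Math. 11 (2000).

\bibitem[BMS]{BMS} A. Bayer, E. Macr\`\i, and P. Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi-Yau threefolds}, Invent. Math. 206 (2016).

\bibitem[BN]{BN} L. Brambila-Paz and P. E. Newstead, \emph{New examples of twisted Brill-Noether loci I}, arXiv:2212.05573. See also Part II, arXiv:2601.11855.

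\bibitem[Br]{Br} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[CNY]{CNY} I. Coskun, H. Nuer, and K. Yoshioka, \emph{Weak Brill-Noether on abelian surfaces}, arXiv:2408.06095.

\bibitem[DW]{DW} G. D. Daskalopoulos and R. A. Wentworth, \emph{On the Brill-Noether problem for vector bundles}, arXiv preprint, October 1995.

\bibitem[JP]{JP} Z. Jiang and G. Pareschi, \emph{Cohomological rank functions on abelian varieties}, arXiv:1707.05888.

\bibitem[LR]{LR} M. Lahoz and A. Rojas, \emph{Chern degree functions}, arXiv:2105.03263.

\bibitem[Me1]{Me1} V. Mercat, \emph{Le probl\`eme de Brill-Noether pour des fibr\'es stables de petite pente}, J. Reine Angew. Math. 506 (1999).

\bibitem[Me2]{Me2} V. Mercat, \emph{Le probl\`eme de Brill-Noether et le th\'eor\`eme de Teixidor}, Manuscripta Math. 98 (1999).

\bibitem[Mo]{Mo} D. Morrison, \emph{On K3 surfaces with large Picard number}, Invent. Math. 75 (1984).

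\bibitem[Mu]{Mu} S. Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. 18 (1978).

\bibitem[P]{P} G. Pareschi, \emph{Syzygies of abelian varieties}, J. Amer. Math. Soc. 13 (2000).

\bibitem[R]{R} A. Rojas, \emph{The basepoint-freeness threshold of a very general abelian surface}, arXiv:2107.01896.

\bibitem[Si]{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

\bibitem[T]{T} M. Teixidor i Bigas, \emph{Brill-Noether theory for stable vector bundles}, Duke Math. J. 62 (1991).

\bibitem[V]{V} C. Voisin, \emph{Sur l'application de Wahl des courbes satisfaisant la condition de Brill-Noether-Petri}, Acta Math. 168 (1992).

\bibitem[YY]{YY} S. Yanagida and K. Yoshioka, \emph{Bridgeland's stabilities on abelian surfaces}, arXiv:1203.0884.

\end{thebibliography}

\end{document}
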